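\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Failure of the Glassey conjecture]{Failure of the Glassey conjecture near the critical power in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Glassey conjecture asserts that $\Box u=|\pa_tu|^p$ has global solutions for small, smooth, compactly supported data in $\R^{1+n}$ whenever $p>1+2/(n-1)$. It is known for $n=2,3$ and, near the critical power, for radial data. We show that it is false in every dimension $n\ge6$: there are $C_0^\infty$ data such that, for all $p$ in an interval starting at $1+2/(n-1)$, the solution of amplitude $\ep$ breaks down within a time polynomial in $1/\ep$. The same holds on exterior domains and for compactly supported perturbations of the metric. For the nonlinearity $(\pa_tu)_+^p$ we obtain breakdown for $n\ge5$ and all powers from $1+2/(n-1)$ up to the golden ratio.
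\end{abstract}

\maketitle

\section{Introduction}

Two conjectures describe the long time behavior of small waves with a power nonlinearity. The Strauss conjecture concerns $\Box u=|u|^p$. The Glassey conjecture \cite{Gl} concerns
\begin{equation}\label{nlw}
\Box u=F(\pa_tu),\qquad (u,\pa_tu)(0)=\ep(f_0,f_1),\qquad f_0,f_1\in C_0^\infty(\R^n),
\end{equation}
with $F(v)=|v|^p$. It predicts global existence for small $\ep$ exactly when
$$p>p_G(n)=1+\frac2{n-1}.$$
Blow up for $p\le p_G$ is known in all dimensions, see \cite{Jo,Zh}. Global existence for $p>p_G$ and $n=2,3$ is due to \cite{Si,HT,Tz}. For $n\ge4$, Hidano, Wang and Yokoyama \cite{HWY} proved it for radial data and $p_G<p<1+2/(n-2)$, together with existence up to time $\exp(c\ep^{1-p})$ for $p=p_G$. See \cite{Wa1,Wa2} for asymptotically flat manifolds and exterior domains, and \cite{DW} for a recent account of the radial restriction.

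The obstacle to removing the symmetry is that $F$ can be differentiated only a few times. The same obstacle confines the lifespan bounds of Wang \cite{Wa3}, for the Strauss problem on asymptotically flat space-times, to $n=3,4$. For the Strauss problem near its critical power in Minkowski space, the obstacle is only technical, by \cite{GLS}. In this paper we show that for the Glassey problem it is real. Our main result, Theorem \ref{main}, says that $p_G(n)$ is not the critical exponent for any $n\ge6$.

The mechanism is as follows. Suppose that $\pa_tu(0)$ vanishes simply on a surface which is very flat at one point. Although the data are smooth, the second iterate then contains a nearly plane singular wave $\ep^p(x_1-t)^{p+1}$. Its part of frequency $1/\mu$ has amplitude $\ep^p\mu^{p+1}$ and does not disperse before a time of about $1/\mu$. Along this beam $\int|\pa_tu|^{p-1}dt$ is about $\ep^{p(p-1)}\mu^{p^2-2}$. This is unbounded as $\mu\to0$ if $p<\sqrt2$, and $p_G(n)<\sqrt2$ precisely when $n\ge6$.

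The strategy of the proof rests on two observations. First, the beam is positive ahead of its front. Hence we can keep $\pa_tu$ positive in an exterior region, where the nonlinearity is smooth and arbitrarily many vector fields may be used. Second, for $p$ near $p_G$, a beam which is still small enough for perturbation theory is already large enough to blow up after it starts to disperse.

That a rough nonlinearity limits the regularity of solutions with smooth data was exploited in \cite{CDW,PT} to prove ill-posedness in high Sobolev spaces. Concentration along a ray is familiar from the Knapp example and from the rough counterexamples of \cite{Li}. We also use Bateman's progressive waves \cite{Ba}, Klainerman--Sobolev inequalities and the far field equation as in \cite{Ho}, and the test function method \cite{MP}.

\section{Notation and setup}

\subsection{Notation}
We write $\Box=\pa_t^2-\Delta$, $\pa=(\pa_t,\nabla)$, $x=(x_1,x')$, $s=t+x_1$ and $m=(n-1)/2$, so that $p_G=1+1/m$. A wave is denoted by $u$ and its time derivative by $v$, with the same indices. For $c>0$ and $z\in\R^{n-1}$, set
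$$Y_{c,z}=x_1-t+\frac{|x'-z|^2}{s+c}.$$
A direct computation shows that $(s+c)^{-m}G(Y_{c,z})$ solves the free wave equation in $\{s>-c\}$, for every function $G$.

Except in Lemma \ref{lin} and Section \ref{sec-one}, we assume $n\ge6$. Fix $p_1\in(p_G,\sqrt2)$ and an even integer $\ell\ge4$ with $\beta:=1-2/\ell>p_1^2-1$. For $p\in[p_G,p_1]$ put
$$\alpha=p+1,\qquad \gamma=\beta-\alpha(p-1)>0 .$$
Then $m(p-1)\ge1$ and $m\beta-\alpha\ge m\gamma$. All implicit constants are uniform in $p\in[p_G,p_1]$ and in $\ep$. We also set
$$M=m+1,\quad k=n+2,\quad N_0=k\ell,\quad N_1=N_0+n,\quad N=3N_1 .$$

To a scale $\mu\in(0,1]$ we attach a width, an angle and a time,
$$w(\mu)=\mu^{1/\ell},\qquad\theta(\mu)=\mu/w,\qquad T(\mu)=w/\theta=\mu^{-\beta},$$
and the vector fields
$$Z_\mu=\{\mu\pa_1,\ w\pa_j\ (j\ge2),\ \theta\Omega_{ij}\},\qquad\Omega_{ij}=x_i\pa_j-x_j\pa_i .$$
We write $Z_\mu^a$ for a product of $|a|$ of them, and $Z=Z_1$. They commute with $\Box$ and $\pa_t$. If $\mu\les\la$, each $Z_\mu^a$ is a multiple of $Z_\la^a$ with a coefficient $O((\mu/\la)^{|a|/\ell})$. If the scale depends on the point, it is frozen before differentiating.

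\subsection{Solutions}
A \emph{weak solution} on $[0,T)$ is a function with $u,\pa_tu\in L^p_{loc}([0,T)\times\R^n)$ which satisfies \eqref{nlw} in the sense of distributions. A \emph{past set} is a subset of $\{t\ge0\}$ containing the solid backward light cone, down to $t=0$, of each of its points. On a past set $\mathcal P$ the linear Cauchy problem is uniquely solvable, and
\begin{equation}\label{energy}
\|\pa\phi(t)\|_{L^2(\mathcal P)}\le\|\pa\phi(0)\|_{L^2(\mathcal P)}+\int_0^t\|\Box\phi(\tau)\|_{L^2(\mathcal P)}d\tau .
\end{equation}
Let $u_L$ be the free wave with data $(f_0,f_1)$. The \emph{Picard iterates} are $u^{(0)}=\ep u_L$ and the solutions of $\Box u^{(j+1)}=F(v^{(j)})$ with the data in \eqref{nlw}.

\subsection{The exterior regions}
For $\xi\in\R^{n-1}$ let $\omega(\xi)=(1-|\xi|^2,2\xi)/(1+|\xi|^2)\in\mathbb S^{n-1}$ and
$$q_\xi=(1+|\xi|^2)(x\cdot\omega(\xi)-t)=x_1-t+2\xi\cdot x'-|\xi|^2s .$$
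Then
\begin{equation}\label{square}
Y_{c,z}=q_\xi-c|\xi|^2-2\xi\cdot z+\frac{|x'-z-(s+c)\xi|^2}{s+c}.
\end{equation}
Let $\mu_0$ be a small constant. For $0<\mu\le\mu_0$ define the past set
$$\HH_\mu=\{(t,x):\ t\ge0,\ x\cdot\omega(\xi)-t\ge\mu\text{ for some }|\xi|\le\theta(\mu)/8\},$$
and let $\DD=\bigcup_\mu\HH_\mu$. The scale of a point $P\in\DD$ is $\la(P)=\max\{\mu\le\mu_0:P\in\HH_\mu\}$. We put
$$\DD_\mu=\{\la(P)\ge\mu\},\qquad\CC=\DD_{\mu_0/2},\qquad
\|g(t)\|_\mu=(\mu w^{2m})^{-1/2}\|g(t)\|_{L^2(\HH_\mu)} .$$
Observe that
\begin{equation}\label{shift}
(t,x)\in\HH_\mu,\ \tau\ge0\quad\Longrightarrow\quad(t,x+\tau e_1)\in\HH_{\min(\mu+\tau/2,\,\mu_0)} .
\end{equation}
Every function which we estimate on $\DD$ vanishes for $|x|\ge t+10$, and statements about points of $\DD$ refer to $|x|\le t+10$. At each time this part of $\DD$ has measure $O((1+t)^{2m})$. Finally, let
$$h=x_1+|x'|^\ell,\qquad\rho=\min(1,h),\qquad Y=Y_{10,0},\qquad X_z=Y_{1,z}+|z|^\ell .$$

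\section{Main results}

\begin{thm}\label{main}
Let $n\ge6$ and $F(v)=|v|^p$. There exist $p^*>p_G(n)$, data $f_0,f_1\in C_0^\infty(\R^n)$ and $\kappa,C,\ep_0>0$ with the following property. For every $p\in[p_G,p^*]$ and $0<\ep\le\ep_0$ there are a time $T_\ep\le C\ep^{-\kappa}$ and a past set $\mathcal R_\ep$ such that
\begin{enumerate}
\item on $\mathcal R_\ep$ the Picard iterates converge to a $C^2$ solution $\bar u$ of \eqref{nlw}, with $0\le\pa_t\bar u\le1$;
\item no weak solution on $[0,T_\ep)$ coincides with $\bar u$ on $\mathcal R_\ep$.
\end{enumerate}
In particular, \eqref{nlw} has no $C^1$ solution on $[0,T_\ep)$, and more generally no weak solution there with $\pa_tu$ locally in $L^p_tL^\infty_x$.
\end{thm}

\begin{rem}
The last assertion follows from (2), because \eqref{energy} and Gronwall's lemma show that such a solution equals $\bar u$ on $\mathcal R_\ep$. Only its bounds on $\mathcal R_\ep$ matter for this. Likewise, if $F$ is replaced by a globally Lipschitz function equal to $F$ on $[-1,1]$, the resulting global solution equals $\bar u$ on $\mathcal R_\ep$. So no limit of such approximations is a weak solution. The breakdown is therefore more than a loss of smoothness.
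\end{rem}

\begin{rem}
By \cite{HWY}, small radial solutions are global for $p$ slightly above $p_G$, and live for an exponentially long time when $p=p_G$. Theorem \ref{main} shows that both statements fail without symmetry.
\end{rem}

Our value of $p^*$ is not explicit. For a one-sided power we get an explicit range, which also covers five dimensions.

\begin{thm}\label{one}
Let $n\ge5$, $p_G\le p<(1+\sqrt5)/2$ and $F(v)=\max(v,0)^p$. There are $f_0,f_1\in C_0^\infty(\R^n)$ such that $\ep u_L$ solves \eqref{nlw} in the past set $\{x_1>t\ge0\}$ and, for $0<\ep\le1$, no weak solution which equals $\ep u_L$ on this set exists beyond the time
$$C\ep^{-\frac{p(p-1)}{1+p-p^2}} .$$
\end{thm}

Section \ref{sec-sob} collects the Sobolev-type estimates on the regions $\HH_\mu$. In Section \ref{sec-beam} we construct the data and analyze the beam. Sections \ref{sec-ex} and \ref{sec-non} prove the two parts of Theorem \ref{main}, and Section \ref{sec-one} proves Theorem \ref{one}. Section \ref{sec-dis} treats other backgrounds and lists what remains open.

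\section{Sobolev-type estimates}\label{sec-sob}

\begin{lem}[Geometry]\label{geo}
The following hold if $\mu_0$ is small enough.

(i) On $\HH_\mu$ we have $h\ge t+(\mu+|x'|^\ell)/2$, $|x_1|\le h$, $x_1\ge t/2-1/4$ and $X_z\ge(\mu+|z|^\ell)/2$. In particular $s+1\simeq1+t$.

(ii) Let $\la\le\mu_0/2$, $w=w(\la)$ and $T=T(\la)$. At time $t$, the set $\{P\in\DD:\la(P)\le\la\}$ has measure $\les\la w^{2m}(1+t/T)^{2m}$. At each of its points, $Y\le5$ and
\begin{equation}\label{zset}
|\{z:X_z\le C\la\}|\gtrsim\min(w^2,\la(1+t))^m .
\end{equation}
\end{lem}

\begin{proof}
We have $\omega_1\ge1/2$ and $|\omega'|\le\theta/4$, and Young's inequality gives $\theta|z|\le\mu+|z|^\ell$. Thus $x\cdot\omega\ge t+\mu$ implies $x_1\ge t+\mu/2-|x'|^\ell/2$, which yields the first two bounds in (i). The third follows from $|x'|\le t+10$, and the fourth from \eqref{square}.

In (ii), there is $|\xi|\le\theta(\la)/8$ with $q_\xi\ge0$. Since $P\notin\HH_{2\la}$, we have
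$$q_{\xi+\eta}=q_\xi+2\eta\cdot(x'-s\xi)-|\eta|^2s\le4\la\quad\text{for }|\eta|\le\theta(\la)/16 .$$
Choosing $|\eta|=\min(\theta/16,\sqrt{\la/(s+1)})$, we see that $z_0=x'-(s+1)\xi$ satisfies
$$|z_0|\les w+\sqrt{\la(1+t)} .$$
Hence $|x'|\les w+\theta t$. By \eqref{shift}, the set has thickness $O(\la)$ in $x_1$, and the measure bound follows. By \eqref{square}, $Y\les\la+w^2$, which is small. Also by \eqref{square}, $X_z\les\la$ for all $|z|\le w$ if $\la(s+1)\ge w^2$, and for all $|z-z_0|^2\le\la(s+1)$ otherwise. This is \eqref{zset}.
\end{proof}

\begin{lem}[Klainerman--Sobolev estimate]\label{ks}
For $(t,x)\in\HH_\mu$,
$$|g(t,x)|\les(1+t/T(\mu))^{-m}\sum_{|a|\le n}\|Z^a_\mu g(t)\|_\mu .$$
\end{lem}

\begin{proof}
Let $x\cdot\omega-t\ge\mu$, with $\omega$ in the cap defining $\HH_\mu$. If $t\le T(\mu)$, apply Sobolev's lemma to $g(t,x+(\mu\tau,w\eta))$ on the cone $|\eta|\le\tau\le1$. These points lie in the same half-space, and the Jacobian is $\mu w^{2m}$.

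If $t\ge T(\mu)$, then $t$ is large and $x/|x|$ is close to $\omega$. For $\eta\perp\omega$ let $R_\eta$ be the rotation by the angle $\theta|\eta|$ in the plane of $\omega$ and $\eta$. There is a truncated cone $\Gamma$ of fixed size and aperture such that $R_\eta\omega$ stays in the cap for $\eta\in\Gamma$. The map
$$(\tau,\eta)\in[0,1]\times\Gamma\mapsto R_\eta(x+\mu\tau\omega)$$
takes values in $\HH_\mu$, is injective, and has Jacobian $\simeq\mu(\theta t)^{2m}=\mu w^{2m}(t/T)^{2m}$. Derivatives in $(\tau,\eta)$ are combinations of the $Z_\mu^a$ with bounded coefficients. Sobolev's lemma applies again.
\end{proof}

Fix a smallest scale $\mu_*\le\mu_0/2$ and a final time $S$. We say that $g$ \emph{has size} $D(\mu,t)$ if
$$\|Z_\mu^ag(t)\|_\mu\le D(\mu,t)\quad\text{for }N_0\le|a|\le N,\ \mu_*\le\mu\le\mu_0,\ t\le S .$$
All our functions $D$ change by a bounded factor when $\mu$ is doubled. Only high derivatives are measured, but they control the lower ones.

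\begin{lem}\label{point}
If $g$ has size $D$, then on $\HH_\mu$, for $|a|\le2N_1$,
\begin{equation}\label{pt}
|Z_\mu^ag|\les\sum_{\la=2^i\mu\le\mu_0,\ i\ge0}D(\la,t)(1+t/T(\la))^{-m}(\mu/\la)^{|a|/\ell}.
\end{equation}
\end{lem}

\begin{proof}
By Taylor's formula and the support condition,
$$|Z^a_\mu g(t,x)|\les\int_0^{C}\tau^{N_0-1}|\pa_1^{N_0}Z_\mu^ag(t,x+\tau e_1)|\,d\tau .$$
Let $\la=\min(\mu+\tau/2,\mu_0)$. By \eqref{shift} and Lemma \ref{ks}, the derivative in the integrand is $\les\la^{-N_0}(\mu/\la)^{|a|/\ell}D(\la,t)(1+t/T(\la))^{-m}$.
\end{proof}

In the other direction, we have three ways to pass from pointwise bounds to norms.

\begin{lem}\label{int}
Let $H$ be a function on $\HH_\mu$.

(a) If $t\le1$ and $|H|\le(\mu/h)^kh^b$ with $0\le b\le3$, then $\|H(t)\|_\mu\les\mu^b(1+t/\mu)^{-2}$.

(b) If $H=0$ on $\CC$ and $|H(P)|\le(\mu/\la)^kD(\la)(1+t/T(\la))^{-m}$, where $\la=\la(P)$ and $D(\la)\la^{-M}$ is nonincreasing, then $\|H(t)\|_\mu\les D(\mu)$.

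(c) If $\|H(t)\|_{L^2}\le\mu^k(1+t)^{-1}$, in particular if $|H|\les\mu^k(1+t)^{-mp}$, then $\|H(t)\|_\mu\les\mu^M(1+t)^{-1}$.
\end{lem}

\begin{proof}
By Lemma \ref{geo}(i), the set where $h\simeq r$ has measure $\les r\,w(r)^{2m}$, and it is empty unless $r\gtrsim\mu+t$. Summing over dyadic $r$ gives (a). Summing over dyadic $\la$, with Lemma \ref{geo}(ii), gives (b). The sums converge, and (c) holds, because $k>M+\frac12+\frac m\ell$ and $k>\frac{11}2+\frac m\ell$.
\end{proof}

\section{The data and the beam}\label{sec-beam}

\subsection{A positive free wave}

\begin{lem}\label{lin}
Let $n\ge3$ and $r_0>0$. Let $V_1$ be the time derivative of a free wave with smooth data supported in $\{|x|\le1\}$. There is a free wave $u_L$ with $C_0^\infty$ data such that $v_L=V_1$ near the space-time origin, and on $\DD$:
\begin{enumerate}
\item $v_L\ge V_1$, and $u_L=0$ for $Y\ge6$;
\item $v_L\gtrsim(1+t)^{-m}$ if $Y\le5$ and $t+|x|\ge r_0$;
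\item $v_L=C(s+10)^{-m}e^{-1/(6-Y)}$ if $5\le Y<6$, with $C>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y'=Y_{10,e}$, where $e$ is a unit vector of $\R^{n-1}$, and let $\delta$ be small. Choose smooth $g_2,g_3\ge0$ as follows. The function $g_2$ is positive exactly on $(\delta,6)$, and $g_2(y)=e^{-1/(6-y)}$ on $[5,6)$. The function $g_3$ equals $1$ for $y\le\frac1{10}-2\delta$ and $0$ for $y\ge\frac1{10}-\delta$. Put
$$V_2=(s+10)^{-m}\big(g_2(Y)+g_3(Y')\big)$$
for $s>-10$, and $V_2=0$ otherwise. In $\{x_1>-1\}$, the support of $V_2$ lies in $\{x_1-t\le6\}\subset\{s\ge-8\}$. So $V_2$ is a smooth free wave there for all $t\in\R$, and it vanishes near the origin. In the same region, $Y\le4$ on the support of $g_3(Y')$, and $Y\le1$ on the support of $V_1$ for $t\ge0$. Also $Y\le6$ is equivalent to $|x+2e_1|\le t+8$.

Suppose that $P\in\DD$, $Y\le2\delta$ and $Y'\ge\frac1{10}-2\delta$. Since $q_\xi\ge64|\xi|^2$, \eqref{square} gives $Y\ge0$, $|\xi|\les\sqrt\delta$ and $|x'|\les\sqrt\delta(s+10)$. Hence
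$$Y'=Y+\frac{1-2x'\cdot e}{s+10}=\frac1{s+10}+O(\sqrt\delta).$$
It follows that $s\les\sqrt\delta$, and then $t+|x|\les\sqrt\delta$. Thus, for small $\delta$, we have $V_2\gtrsim(1+t)^{-m}$ at all the points in (2).

To the given free wave add $A\int_{-\infty}^tV_2\,d\tau$, and multiply the data of the added term by a function of $x_1$ which is $1$ for $x_1\ge-1/2$ and $0$ for $x_1\le-3/4$. The resulting data are in $C_0^\infty$. By finite speed of propagation, their free wave satisfies $v_L=V_1+AV_2$ on $\DD$ and near the origin. Since $|V_1|\les(1+t)^{-m}$, it suffices to take $A$ large.
\end{proof}

For Theorem \ref{main} we take $V_1$ to come from the data $(0,\chi h)$, where $\chi=1$ near $0$, and we let $(f_0,f_1)$ be the data of $u_L$. Near the origin,
$$V_1=\sum_{j\ge0}\frac{t^{2j}\Delta^jh}{(2j)!}.$$
Give $t$ and $x_1$ the weight $1$, and $x'$ the weight $1/\ell$. Every monomial of $V_1-h$ has weight at least $2$. By Lemma \ref{geo}(i), near the origin in $\DD$ we get
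\begin{equation}\label{corner}
|Z_h^ah|\les h,\qquad|Z_h^a(V_1-h)|\les h^2 .
\end{equation}
We choose $r_0$ so small that $V_1\simeq h$ on $\DD\cap\{t+|x|\le r_0\}$. All $Z^av_L$ are $O((1+t)^{-m})$, as free waves with $C_0^\infty$ data. All $Z^aY$ are bounded, because $\Omega_{1j}Y=(Y-10)x_j/(s+10)$. Therefore, on $\DD\cap\{Y<6\}$,
\begin{equation}\label{vL}
v_L\simeq(1+t)^{-m}\rho\,e^{-1/(6-Y)},\qquad|Z_\rho^av_L|\les(6-Y)^{-2|a|}v_L .
\end{equation}

\subsection{The second iterate}
From now on $\ep$ is small and $2\le S\le\exp((\log\ep)^2)$. Put
$$\ep_1=\ep^{(1+p)/2},\qquad D_\nu(\mu)=\nu\ep^p\mu^\alpha+\ep_1\mu^M\quad(0<\nu\le1),$$
so that $\ep^p\log S\ll\ep_1\ll\ep$. Define
$$\Sigma(P)=\sum_{\la=2^i\la(P)\le\mu_0,\ i\ge0}\la^\alpha(1+t/T(\la))^{-m}.$$
The terms behave like $\la^\alpha$ for $T(\la)\ge t$, and like $\la^{\alpha-m\beta}t^{-m}$ for $T(\la)\le t$. So $\Sigma$ is comparable to its largest term. By Lemma \ref{point},
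\begin{equation}\label{sup}
g\text{ has size }D_\nu\quad\Longrightarrow\quad|g|\les\nu\ep^p\Sigma+\ep_1(1+t)^{-m}.
\end{equation}
Let $u_B$ solve $\Box u_B=v_L^p$ on $\DD$ with zero data. Thus $u^{(1)}=\ep u_L+\ep^pu_B$.

\begin{lem}[The beam]\label{beam}
The function $\ep^pv_B$ has size $C\min(D_1(\mu),\ep_1t\mu^p)$. On $\DD_{\mu_*}\setminus\CC$, for $1\le t\le S$,
\begin{equation}\label{low}
\ep^pv_B\ge c\,\ep^p\Sigma-C\ep_1(1+t)^{-m}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{vL} and Lemma \ref{int}(a),(c), for $N_0\le|a|\le N$,
$$\|Z_\mu^av_L^p(t)\|_\mu\les\mu^p(1+t/\mu)^{-2}+\mu^M(1+t)^{-1}.$$
The first assertion follows from \eqref{energy}. For the second we compare $u_B$ with an explicit function.

\emph{The model.} Since $1<p<2$, the number $c_p=1/(2\Gamma(-p))$ is positive. Let $\chi_0=1$ on $(-\infty,\frac12]$ and $\chi_0=0$ on $[1,\infty)$. Let $\chi_1$ equal $1$ near the origin and be supported in $\{t+|x|<1\}$. Define
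$$G(y)=c_p\pi^{-m}\chi_0(y)\int_1^\infty e^{-\La y}\La^{m-p-3}d\La$$
and
$$u_*=(s+1)^{-m}\int G(X_z)\,dz+c_p\chi_1\int_1^\infty\big(e^{-\La(h+t)}-2e^{-\La h}\big)\La^{-p-3}d\La .$$
The first term is a free wave on $\DD$. In it only $|z|\le2$ contributes, and it vanishes for $|x|>t+3$.

We claim that on $\HH_\mu$, for $N_0\le|a|\le N$,
\begin{equation}\label{err}
\begin{gathered}
|Z_\mu^a(\Box u_*-v_L^p)|\les(\mu/\rho)^k\rho^{p+1/4}(1+t)^{-mp},\\
|\pa Z_\mu^au_*(0,x)|\les(\mu/\rho)^k\rho^{\alpha+1/4}.
\end{gathered}
\end{equation}
Away from the origin this is clear from \eqref{vL}. Near the origin, terms with bounded derivatives contribute $O(\mu^k)$ and can be ignored. We use the following elementary fact. If $|Z^a_{1/\La}H_\La|\les e^{-c\La h}$ and $0<b\le3$, then for $|a|\ge N_0$
\begin{equation}\label{lap}
\Big|Z_\mu^a\int_1^\infty H_\La\La^{-b-1}d\La\Big|\les\Big(\frac\mu h\Big)^k\int_0^\infty(\La h)^ke^{-c\La h/2}\La^{-b-1}d\La\les\Big(\frac\mu h\Big)^kh^b .
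\end{equation}
Such bounds on $H_\La$ are checked in the variables $(\La t,\La x_1,\La^{1/\ell}x')$. In these variables the fields $Z_{1/\La}$ have polynomial coefficients, uniformly in $\La\ge1$.

For the first bound in \eqref{err}, we have
$$\Box\big(e^{-\La(h+t)}-2e^{-\La h}\big)=2\La^2e^{-\La h}+\La^{2/\ell}H_\La,$$
with $H_\La$ as above. Moreover $2c_p\int_1^\infty e^{-\La h}\La^{-p-1}d\La$ equals $h^p$ plus an entire function of $h$. Now use \eqref{lap}, and compare $h^p$ with $v_L^p$ by \eqref{corner}.

For the second bound, removing $\chi_0$ changes $u_*$ by a smooth function. The first term of $u_*$ then becomes $c_p\int_1^\infty\Phi_\La\La^{-p-3}d\La$, where
$$\Phi_\La=\pi^{-m}e^{-\La(x_1-t)}\int\exp\Big(-|\zeta|^2-\big|\La^{1/\ell}x'+\varsigma\sqrt{s+1}\,\zeta\big|^\ell\Big)d\zeta,\qquad\varsigma=\La^{\frac1\ell-\frac12}.$$
For $\varsigma=0$ this expression is $e^{-\La(h-t)}$. At $t=0$, for every value of $\varsigma$ between $0$ and $\La^{1/\ell-1/2}$, the total exponent is at most $-c\La h-|\zeta|^2/2$. Indeed $x_1\ge-|x'|^\ell/2$, and either $|\varsigma\sqrt{s+1}\,\zeta|\le\La^{1/\ell}|x'|/(4\ell)$, or else $|\zeta|^2\gtrsim\La|x'|^2\gg\La|x'|^\ell$. The mean value theorem in $\varsigma$ gives, at $t=0$,
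$$|\pa Z_{1/\La}^a(\Phi_\La-e^{-\La(h-t)})|\les\La^{3/4}e^{-c\La h}.$$
Since $e^{-\La(h-t)}+e^{-\La(h+t)}-2e^{-\La h}$ has zero Cauchy data, the computation \eqref{lap} completes the proof of \eqref{err}.

By \eqref{err}, Lemma \ref{int} and \eqref{energy}, the function $\ep^p(v_B-v_*)$ has size $C\ep^p(\mu^{\alpha+1/4}+\mu^M\log S)$. For any fixed $\nu$ this is at most $D_\nu$ once $\ep$ is small. By \eqref{sup}, it remains to show that $v_*\ge c\Sigma-C(1+t)^{-m}$ for $t\ge1$.

\emph{Positivity.} For $t\ge1$,
$$v_*=(s+1)^{-m}\int\Big[-G'(X_z)\Big(1+\frac{|x'-z|^2}{(s+1)^2}\Big)-\frac{mG(X_z)}{s+1}\Big]dz .$$
As $y\downarrow0$ we have $-G'(y)\simeq y^{\alpha-m}$ and $G=o(|G'|)$, because $\alpha<m$. So on $|z|\le2$ the bracket is at least $cX_z^{\alpha-m}-C$. By \eqref{zset}, for each $\la\in[\la(P),\mu_0/2]$,
$$v_*+C(1+t)^{-m}\gtrsim(1+t)^{-m}\la^{\alpha-m}\min(w(\la)^2,\la(1+t))^m\simeq\la^\alpha(1+t/T(\la))^{-m}.$$
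Taking the largest of these terms finishes the proof.
\end{proof}

\section{Long time existence in the exterior region}\label{sec-ex}

The strength of the beam at the scale $\mu$ is measured by
$$\NN(\mu)=(\ep^p\mu^\alpha)^{p-1}T(\mu)=\ep^{p(p-1)}\mu^{-\gamma}.$$

\begin{prop}\label{exist}
There is $c_1>0$ such that the following holds for small $\ep$. Let $\mu_*\le\mu_0/2$ and $T(\mu_*)\le S\le\exp((\log\ep)^2)$, and suppose that
\begin{equation}\label{small}
\NN(\mu_*)\big(1+\log(S/T(\mu_*))\big)\le c_1 .
\end{equation}
Then the Picard iterates converge on $\DD_{\mu_*}\cap\{t\le S\}$ to a $C^2$ solution with $0\le v\le1$. For $t\ge1$ it satisfies
\begin{align}
v&\gtrsim\ep^p\Sigma&&\text{outside }\CC,\label{concl1}\\
|Z^a_\mu v|&\les(\ep+\ep^p\mu^\alpha T(\mu)^m)t^{-m}&&\text{on }\HH_\mu,\ \mu\ge\mu_*,\ |a|\le2 .\label{concl2}
\end{align}
\end{prop}

\begin{proof}
In Steps 1--4 we write $v=v^{(j)}$ and $\tilde v=v-\ep v_L$. By induction, all iterates vanish for $Y\ge6$.

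\emph{Step 1: the region $\CC$.} Let $\Theta=\exp\big(\frac{1+p}{2(6-Y)}\big)$. We show by induction that
\begin{equation}\label{coarse}
\|\Theta Z^a\tilde v(t)\|_{L^2(\CC)}\le\ep_1,\qquad|a|\le N .
\end{equation}
Assume this for the $j$th iterate. Lemma \ref{ks}, applied to $e^{1/(6-Y)}Z^a\tilde v$, gives $|Z^a\tilde v|\les\ep_1v_L$ for $|a|\le N-n$. Hence $v\simeq\ep v_L$. By \eqref{vL} and the chain rule,
$$|Z^aF(v)|\les(6-Y)^{-2N}v^{p-1}\Big(v+\sum_{|b|\le N}|Z^b\tilde v|\Big),\qquad |a|\le N.$$
The powers of $6-Y$ are absorbed by the exponential in \eqref{vL}, so
\begin{equation}\label{coarseF}
\|\Theta Z^aF(v)\|_{L^2(\CC)}\les\ep^p(1+t)^{-1}.
\end{equation}
In particular $F(v)$ is in $H^N$ across $Y=6$. The sets $\{Y\ge y\}$ are exteriors of forward light cones, hence past sets. So \eqref{energy} holds with the weight $\Theta$. Since $\ep^p\log S\ll\ep_1$, we get \eqref{coarse} for the next iterate.

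\emph{Step 2: positivity outside $\CC$.} We show by induction on $j\ge1$ that, for a small fixed $\nu$,
\begin{equation}\label{ind}
g=\tilde v-\ep^pv_B\quad\text{has size}\quad\min(D_\nu(\mu),\ep_1t\mu^p).
\end{equation}
For $j=1$ we have $g=0$. Assume \eqref{ind}. By Lemma \ref{beam}, $\tilde v$ has size $C\min(D_1,\ep_1t\mu^p)$.

Fix $P\in\DD_{\mu_*}\setminus\CC$ and let $\la=\la(P)$. Let $W$ be the right side of \eqref{pt} with $\mu=\la$, $a=0$ and $D=\min(D_1,\ep_1t\mu^p)$. Then $|\tilde v|\les W$. If $t\le1$, then $W\les\ep_1t\les\ep_1v_L$. If $t\ge1$, then $W\les\ep^p\Sigma+\ep_1v_L$, while \eqref{low} and \eqref{sup} give $v\gtrsim\ep v_L+\ep^p\Sigma$ provided $\nu$ is small. We fix $\nu$ accordingly. In both cases
\begin{equation}\label{pos}
v\simeq V:=\ep v_L+W .
\end{equation}

\emph{Step 3: the nonlinear term.} Let $B=D_1(\la)(1+t/T(\la))^{-m}$. The term of $W$ with scale $\la'$ is at most $B(\la'/\la)^M$, and $k>M$. Put
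$$\eta=\min(1,B/W)+(\la/\rho)^k\les1,\qquad\vartheta(a)=\min(1,|a|/N_0).$$
H\"older's inequality in the sum \eqref{pt}, and \eqref{vL}, give
\begin{equation}\label{symb}
|Z_\la^a\tilde v|\les W\eta^{\vartheta(a)}\quad(|a|\le2N_1),\qquad|Z_\la^av_L|\les v_L\eta^{\vartheta(a)}\quad(|a|\le N).
\end{equation}
Now write
$$H=F(v)-F(\ep v_L)=p\tilde v\int_0^1v_\tau^{p-1}d\tau,\qquad v_\tau=\ep v_L+\tau\tilde v\simeq\ep v_L+\tau W,$$
where the last relation follows from \eqref{pos}. For $N_0\le|a|\le N$ and $P\in\HH_\mu$, the function $Z_\mu^aH$ is a sum of integrals of terms
$$Z_\mu^{a_0}\tilde v\cdot v_\tau^{p-1}\prod_{i\ge1}\frac{Z_\mu^{a_i}v_\tau}{v_\tau},\qquad\sum_{i\ge0}|a_i|=|a| .$$
Expand $v_\tau$ in the numerators. If no factor $\tilde v$ carries more than $2N_1$ derivatives, then \eqref{symb} and $\sum\vartheta(a_i)\ge1$ bound the term by $V^{p-1}(\mu/\la)^kW\eta$. Otherwise exactly one factor does, and the others are controlled by \eqref{symb} and $\tau W\les v_\tau$. Altogether
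\begin{equation}\label{nl}
|Z_\mu^aH|\les V^{p-1}\Big((\mu/\la)^kB+(\mu/\rho)^kW+\sum_{N_0\le|b|\le N}|Z_\mu^b\tilde v|\Big).
\end{equation}
For $t\ge1$ we have $\rho=1$ and $\la^kW\les B$, so the middle term is dominated by the first. For $t\le1$ its contribution is $\les\ep^{p-1}\ep_1(\mu/h)^kh^p$. On $\CC$ we use \eqref{coarseF}, which also holds for $F(\ep v_L)$. With $K(t)=\sup V^{p-1}$ at time $t$, Lemma \ref{int} gives
\begin{equation}\label{src}
\|Z_\mu^aH(t)\|_\mu\les K(t)D_1(\mu)+\frac{\ep^{p-1}\ep_1\mu^p}{(1+t/\mu)^2}+\frac{\ep^p\mu^M}{1+t}.
\end{equation}

\emph{Step 4: closing the induction.} Let $T_*=T(\mu_*)$. On $\DD_{\mu_*}$ we have $\Sigma\les t^{-\alpha/\beta}$ for $1\le t\le T_*$, and $\Sigma\les\mu_*^\alpha(T_*/t)^m$ for $t\ge T_*$. Since $\alpha(p-1)<\beta$ and $m(p-1)\ge1$, condition \eqref{small} gives
$$\int_0^SK(t)\,dt\les\ep^{p-1}\log S+c_1 .$$
The next remainder $g$ is $\pa_t\phi$, where $\Box\phi=H$ with zero data. By \eqref{energy} and \eqref{src}, it has size
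$$C\big[(c_1+\ep^{p-1}\log S)D_1(\mu)+\ep^{p-1}\ep_1\mu^\alpha+\ep^p\mu^M\log S\big].$$
This is at most $D_\nu(\mu)$ if $c_1\ll\nu$ and $\ep$ is small. For $t\le1$ we have $K\les\ep^{p-1}$, so the right side of \eqref{src} is $\ll\ep_1\mu^p$, which gives the bound $\ep_1t\mu^p$. For $t\ge1$ that bound follows from $D_\nu\le\ep_1\mu^p$. This proves \eqref{ind}.

Finally, all iterates satisfy $0\le v^{(j)}\le1$. So \eqref{energy}, applied to their differences, shows that they converge in the energy norm. The limit inherits the bounds above. In particular $v$ is continuous and has several bounded spatial derivatives, so $u\in C^2$ by the equation. Step 2 gives \eqref{concl1}, and Lemma \ref{point} together with $\alpha<m\beta$ gives \eqref{concl2}.
\end{proof}

\section{Nonexistence}\label{sec-non}

We now prove Theorem \ref{main}. We choose, in this order, a large $A$, a large $J$ and a small $\delta$, all independent of $p$ and $\ep$. Put $L=A/\delta$ and $\sigma=m(p-1)-1\ge0$. Then choose $p^*\in(p_G,p_1]$ so that $\sigma L\le1$ for $p\le p^*$. Define $\mu_1$ by $\NN(\mu_1)=\delta$, and let
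$$\mu_2=J\mu_1,\quad T_1=T(\mu_1),\quad\theta_1=\theta(\mu_1),\quad a_1=\ep^p\mu_1^\alpha T_1^m,\quad T_\ep=e^LT_1 .$$
Then
$$T_\ep\les\ep^{-p(p-1)\beta/\gamma},\qquad a_1^{p-1}=\delta T_1^\sigma,$$
and in particular $a_1\ge\ep$ for small $\ep$. We require
$$J^{-\gamma}(2A+\log J)\le c_1,\qquad\delta\,(1+\log(2/\delta))\le c_1 .$$
Proposition \ref{exist} then applies both to $(\mu_*,S)=(\mu_1,2T_1/\delta)$ and to $(\mu_*,S)=(\mu_2,T_\ep)$. This proves part (1) on
$$\mathcal R_\ep=\big(\DD_{\mu_1}\cap\{t\le2T_1/\delta\}\big)\cup\big(\DD_{\mu_2}\cap\{t\le T_\ep\}\big).$$

Suppose that $u$ is a weak solution on $[0,T_\ep)$ which equals $\bar u$ on $\mathcal R_\ep$. Use the coordinates $r=|x|$, $\omega=x/r$ and $\varrho=r-t$, and put $U=r^mu$ and $a=r^mv$. We consider
$$T_1/\delta\le r\le T_\ep,\qquad\omega=\omega(\xi)\text{ with }|\xi|\le\theta_1/8 .$$
Such a point belongs to $\HH_{\min(\varrho,\mu_0)}$ if $\varrho\ge\mu_1$, and its scale is at most $\varrho$. By \eqref{concl1},
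\begin{equation}\label{in}
a\ge0\quad(\varrho\ge\mu_1),\qquad a\gtrsim a_1\quad(\mu_1\le\varrho\le2\mu_1),\qquad\text{if }r\le2T_1/\delta .
\end{equation}
Let $U_2(r,\omega)$ be the value of $U$ at $\varrho=\mu_2$. Since $U=0$ for $\varrho\ge10$, we have $U_2=\int_{\mu_2}^{10}a\,d\varrho$. By \eqref{concl2},
\begin{equation}\label{U2}
|U_2|+|\Delta_\omega U_2|\les a_1\int_{\mu_2}^{10}\theta(\min(\varrho,\mu_0))^{-2}d\varrho\les a_1\mu_1\theta_1^{-2}=a_1T_1 .
\end{equation}
In the layer $\mu_1\le\varrho\le\mu_2$ we only know that $|U-U_2|\le\int_{\mu_1}^{\mu_2}|a|\,d\varrho$.

We test the equation with $r^{-m}\chi(r)f(\varrho)\psi(\omega)$. For smooth $f$, an integration by parts in $t$ gives
\begin{equation}\label{test}
\iiint\big(r^{-1-\sigma}|a|^p\chi+2a\chi'\big)f\psi=\iiint Uf\Big(\frac{\chi}{r^2}\big(m(m-1)\psi-\Delta_\omega\psi\big)-\chi''\psi\Big),
\end{equation}
with the measure $dr\,d\varrho\,d\omega$. No derivative of $f$ remains. So by approximation we may take
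$$f=1_{[\mu_1,2\mu_1]}+J^{-1}1_{(2\mu_1,\mu_2]},\qquad\int f\le2\mu_1 .$$
Let $\psi$ be a high power of $(1-64|\xi|^2/\theta_1^2)_+$. With $\hat r=r/T_1$, let
$$\chi=\zeta_1(\delta\hat r)\,\zeta_2(L^{-1}\log\hat r).$$
Here $\zeta_1$ increases from $0$ to $1$ on $[1,2]$, and $\zeta_2$ decreases from $1$ to $0$ on $[\frac12,1]$. Taking these to be high powers as well, we have
$$|\Delta_\omega\psi|\les\theta_1^{-2}\psi^{1/p},\qquad|\chi''|\les r^{-2}\chi^{1/p},\qquad|\chi'|\les(Lr)^{-1}\chi^{1/p}\ \text{ for }\hat r\ge2/\delta .$$

Put $\hat a=a/a_1$ and $d\pi=(\mu_1\theta_1^{2m})^{-1}f\,d\varrho\,d\omega$, restricted to the support of $\psi$. The total mass of $\pi$ is $O(1)$, uniformly in $J$. Divide \eqref{test} by $a_1\mu_1\theta_1^{2m}$, and estimate its terms as follows.
\begin{itemize}
\item By \eqref{in}, the term $2a\chi'$ contributes at least a constant $c>0$ on $\hat r\le2/\delta$.
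\item In the nonlinear term, $a_1^{p-1}T_1^{-\sigma}=\delta$ and $\hat r^{-\sigma}\ge e^{-1}$.
\item On the right, $U_2$ contributes $O(\delta)$. This follows from \eqref{U2} after moving $\Delta_\omega$ onto $U_2$.
\item For the rest of the right side, $\int f|U-U_2|\,d\varrho\le2\mu_1J\int f|a|\,d\varrho$ and $\mu_1\theta_1^{-2}=T_1$.
\end{itemize}
With integrals over $1/\delta\le\hat r\le e^L$, we obtain
$$c+\frac\delta e\iint\chi\psi|\hat a|^p\,d\pi\frac{d\hat r}{\hat r}\le C\delta+C\iint\Big(\frac1L+\frac J{\hat r}\Big)(\chi\psi)^{1/p}|\hat a|\,d\pi\frac{d\hat r}{\hat r}.$$
By Young's inequality the terms containing $\hat a$ on the right are absorbed on the left. With $p'=p/(p-1)$, what remains is
$$c\le C\delta+C\delta^{-\frac1{p-1}}\int_{1/\delta}^{e^L}\Big(\frac1L+\frac J{\hat r}\Big)^{p'}\frac{d\hat r}{\hat r}\le C\Big(A^{-\frac1{p-1}}+J^{p'}\delta\Big).$$
Here $c$ and $C$ do not depend on $A$, $J$ or $\delta$. So the inequality is false if $A$ is large and $\delta$ is small in terms of $J$. This proves part (2), and Theorem \ref{main}. \qed

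\section{The one-sided nonlinearity}\label{sec-one}

We prove Theorem \ref{one}. Let $y=t-x_1$. Apply Lemma \ref{lin}, with any admissible $\ell$, to a wave which equals $-y^2/2$ near the origin, and change the sign of the result. Since $\{y<0\}\cap\{t\ge0\}\subset\DD$, we get a free wave with $v_L\le0$ on this set and $v_L=y$ near the origin. So $\ep u_L$ solves \eqref{nlw} for $y<0$.

Let $u$ be a weak solution on $[0,S)$ which equals $\ep u_L$ for $y<0$, where $S$ is large. Then $\phi=u-\ep u_L$ has zero data, is supported in $\{y\ge0\}$, and solves $\Box\phi=F\ge0$. Let $f$ be a high power of $(1-\,\cdot\,)_+$, let $K$ be a large constant, and define the free wave
$$B=\Big(1-\frac s{2S}\Big)^{-m}f\Big(KS\Big(y+\frac{|x'|^2}{2S-s}\Big)\Big).$$
For $b\le S$ let $\varphi_b=\zeta_2(s/b)B$, with $\zeta_2$ as in Section \ref{sec-non}. In $\{y\ge0,\ t\ge0\}$ its support satisfies $y\le1/(KS)$ and $|x'|^2\le3/K$. We have
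$$\Box\varphi_b=4b^{-1}\zeta_2'(s/b)\,\pa_yB\ge0,$$
where $\pa_y$ is taken at fixed $s$. Put $\Psi_b=\int_t^\infty\Box\varphi_b\,d\tau$. Along a $t$-line the argument of $f$ increases at a rate at least $KS$, and $\zeta_2$ decreases. Hence, for $y\ge0$ and $b\gg1/S$,
$$0\le\Psi_b\les b^{-1}\varphi_b^{1/p}1_{\{s\simeq b\}},\qquad I_b:=\iint F\varphi_b=\iint\pa_t\phi\,\Psi_b .$$
All integrals here are over $\{y\ge0,\ t\ge0\}$. By H\"older's inequality,
\begin{equation}\label{Ib}
I_b+\ep\iint v_L\Psi_b=\iint\pa_tu\,\Psi_b\les I_b^{1/p}\,b^{-1}(b/S)^{1/p'}.
\end{equation}

First let $b=b_0$ be a small constant, so that $v_L=y$ on the support of $\Psi_b$. Then
$$\iint v_L\Psi_b=\frac12\iint y^2\Box\varphi_b\gtrsim S^{-2},$$
and \eqref{Ib} gives $I_{b_0}\gtrsim\ep^pS^{-p-1}$. Next let $b=S$. Since $|v_L|\les(1+t)^{-m}$, \eqref{Ib} gives
$$I_S\les S^{-p'}+\ep S^{-m-1}\les S^{-p'},$$
because $m\ge1/(p-1)$. Finally $I_{b_0}\le I_S$, so that $\ep^p\les S^{p-1/(p-1)}$. The exponent is negative exactly when $p^2-p<1$, and the stated bound on $S$ follows. \qed

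\section{Discussion}\label{sec-dis}

\subsection{Exterior domains and perturbed metrics}
The proof of Theorem \ref{main} uses the equation only on $\DD$, which is contained in $\{x_1\ge t-|x'|\}$. Consider a space-time which is Minkowskian outside a cylinder $\R_+\times B$, where $B$ is a ball. After a translation, $B$ lies far out on the negative $x_1$-axis, away from $\DD$ and from the support of the data. Theorem \ref{main} therefore holds verbatim outside any compact obstacle, with any boundary condition, and for any perturbation of the metric supported in such a cylinder. These backgrounds include the nontrapping ones, which satisfy the local energy assumption of \cite{Wa3}. So the radial hypothesis in the high dimensional results of \cite{HWY,Wa1,Wa2} cannot be dropped when $n\ge6$.

\subsection{Remaining questions}
We have shown that $p_G$ is not the critical exponent for $n\ge6$, but we have not determined the true one. The beam of Section \ref{sec-beam} outgrows the linear regime for every $p<\sqrt2$, whereas our proof of breakdown needs $p$ close to $p_G$. In five dimensions Theorem \ref{one} rules out any existence proof which uses only the size and H\"older regularity of $F$ and $F'$, but it does not decide the case $F(v)=|v|^p$. Neither theorem applies when $n=4$, where $p_G=5/3$ exceeds the golden ratio. Finally, we do not address weak solutions which depart from the classical solution inside $\mathcal R_\ep$.

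\begin{thebibliography}{99}
\bibitem{Ba} H. Bateman, The conformal transformations of a space of four dimensions and their applications to geometrical optics, Proc. London Math. Soc. (2) 7 (1909), 70--89.
\bibitem{CDW} T. Cazenave, F. Dickstein and F. B. Weissler, Non-regularity in H\"older and Sobolev spaces of solutions to the semilinear heat and Schr\"odinger equations, Nagoya Math. J. 226 (2017), 44--70.
\bibitem{DW} W. Dai and C. Wang, Global existence for quasilinear wave equations on hyperbolic space, arXiv:2607.16063.
\bibitem{GLS} V. Georgiev, H. Lindblad and C. D. Sogge, Weighted Strichartz estimates and global existence for semilinear wave equations, Amer. J. Math. 119 (1997), 1291--1319.
\bibitem{Gl} R. T. Glassey, review of \cite{Si}, Mathematical Reviews.
\bibitem{HT} K. Hidano and K. Tsutaya, Global existence and asymptotic behavior of solutions for nonlinear wave equations, Indiana Univ. Math. J. 44 (1995), 1273--1305.
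\bibitem{HWY} K. Hidano, C. Wang and K. Yokoyama, The Glassey conjecture with radially symmetric data, J. Math. Pures Appl. 98 (2012), 518--541.
\bibitem{Ho} L. H\"ormander, Lectures on nonlinear hyperbolic differential equations, Springer, 1997.
\bibitem{Jo} F. John, Blow-up for quasilinear wave equations in three space dimensions, Comm. Pure Appl. Math. 34 (1981), 29--51.
\bibitem{Li} H. Lindblad, A sharp counterexample to the local existence of low-regularity solutions to nonlinear wave equations, Duke Math. J. 72 (1993), 503--539.
\bibitem{MP} E. Mitidieri and S. I. Pohozaev, A priori estimates and the absence of solutions of nonlinear partial differential equations and inequalities, Proc. Steklov Inst. Math. 234 (2001).
\bibitem{PT} B. Pineau and M. A. Taylor, On the optimal Sobolev threshold for evolution equations with rough nonlinearities, arXiv:2505.14966.
\bibitem{Si} T. C. Sideris, Global behavior of solutions to nonlinear wave equations in three dimensions, Comm. Partial Differential Equations 8 (1983), 1291--1323.
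\bibitem{Tz} N. Tzvetkov, Existence of global solutions to nonlinear massless Dirac system and wave equation with small data, Tsukuba J. Math. 22 (1998), 193--211.
\bibitem{Wa1} C. Wang, The Glassey conjecture on asymptotically flat manifolds, Trans. Amer. Math. Soc. 367 (2015), 7429--7451.
\bibitem{Wa2} C. Wang, The Glassey conjecture for nontrapping obstacles, J. Differential Equations 259 (2015), 510--530.
\bibitem{Wa3} C. Wang, Long time existence for semilinear wave equations on asymptotically flat space-times, Comm. Partial Differential Equations 42 (2017), 1150--1174.
\bibitem{Zh} Y. Zhou, Blow up of solutions to the Cauchy problem for nonlinear wave equations, Chinese Ann. Math. Ser. B 22 (2001), 275--280.
\end{thebibliography}

\end{document}
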